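\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\M}{{\cal M}}
\newcommand{\N}{{\cal N}}
\newcommand{\J}{{\cal J}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\g}{{\bar g}}
\newcommand{\ha}{{\hat\alpha}}
\newcommand{\hb}{{\hat\beta}}
\newcommand{\ft}{{\mathfrak t}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\End}{End}
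\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\ch}{ch}

\title{Quantum Mumford relations and S-duality\\ on the moduli space of Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the $\C^*$-equivariant small quantum cohomology ring of the moduli space of rank $2$ stable Higgs bundles of odd degree over a Riemann surface $\Sigma$ of any genus $g\geq 2$. All relations come from one residue formula on the Seiberg--Witten curve of $N=2^*$ Yang--Mills theory. Their coefficients are modular forms for $\Gamma_0(2)$, which is the form S-duality takes for this ring. We also find the spectrum of the ring and all its local factors. These are built from deformations of the cohomology of symmetric products of $\Sigma$, sitting at the three nodal Seiberg--Witten curves, and from the cohomology of the Jacobian, sitting at solutions of a torsion condition.
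\end{abstract}

\section{Introduction}

S-duality is a conjectural modular symmetry of supersymmetric Yang--Mills theory, and it can be tested in the geometry of moduli spaces. Sen \cite{sen} used it to predict the $L^2$ harmonic forms on spaces of monopoles. In search of an analogue, Hausel \cite{hausel} studied Hitchin's moduli space $\M$ \cite{hitchin} of rank $2$ stable Higgs bundles with fixed determinant of degree $1$ over a Riemann surface $\Sigma$ of genus $g\geq2$. He showed that its intersection form is zero, using relations modelled on Mumford's relations for the moduli space $\N$ of stable bundles. He also pointed out that $\M$ enters the gauge theory as the target of the topological $\sigma$-model of \cite{bjsv}.

The vanishing theorem has since been extended to higher rank by Heinloth \cite{heinloth}, and Hausel and Thaddeus \cite{ht1,ht2} have found generators and relations for the cohomology ring. The coupling constant, on which S-duality acts, does not appear in these results. It appears in the operator algebra of the $\sigma$-model, which is the quantum cohomology. As $\M$ is holomorphic symplectic, the quantum product is interesting only equivariantly, for the torus $\T=\C^*$ which scales the Higgs field. We are led to the following question.

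\begin{problem}
What are the relations in the equivariant quantum cohomology of the moduli space of Higgs bundles, and are they modular?
\end{problem}

Let $t$ be the weight of the Higgs field, and let $\alpha,\beta,\psi_1,\dots,\psi_{2g}$ be the universal classes. The group $\Gamma$ of $2$-torsion points of the Jacobian $\J$ acts on $\M$. We study the ring $H^*_\T(\M;\Q)^\Gamma[[q]]$ with the small quantum product, where $q^k$ counts curves on which $\alpha$ has degree $k$. The moduli space of all rank $2$, degree $1$ stable Higgs bundles is the free quotient $(\M\times T^*\J)/\Gamma$, and $T^*\J$ has no rational curves. So its entire quantum cohomology is the tensor product of our ring with $H^*(\J)$. We write $QH$ for our ring at $t=1$. The relations for general $t$ are recovered by homogenizing.

To state the answer put $\g=g-1$ and $\gamma=-2\sum_{i\le g}\psi_i\psi_{i+g}$. Let $\int d\psi$ be the coefficient of $\gamma^g/g!$ in the exterior algebra $\bigwedge(\psi)$. With the theta constants $\theta_3=\sum q^{k^2}$, $\theta_4=\sum(-q)^{k^2}$ and $\theta_2^4=\theta_3^4-\theta_4^4$, put
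$$e_1=-\frac{\theta_2^4+\theta_3^4}3,\qquad e_2=\frac{\theta_2^4-\theta_4^4}3,\qquad e_3=\frac{\theta_3^4+\theta_4^4}3 .$$
Modulo $q^2$ these are $-\frac13-8q$, $-\frac13+8q$ and $\frac23$. Let $\Delta=\prod(u-e_i)$, and write a prime for $d/du$. The Seiberg--Witten curve \cite{sw} is
$$C_u:\quad y^2=\prod_{i<j}\bigl(x+(u-e_i)(u-e_j)\bigr).$$
It has the point $P=(0,\Delta)$ and the $2$-torsion points $T_j=(-\Delta/(u-e_j),0)$. Uniformize it by $dv=dx/2y$, with Weierstrass functions $\sigma,\zeta,\wp$, and lift $P$ and $T_j$ to the $v$-plane. Put
$$\delta=-2\gamma/\Delta,\qquad v_j=\g P-T_j+\delta,$$
\begin{equation}\label{Omega}
\Omega_j(s)=\frac{\sigma(s+v_j)}{\sigma(s)\sigma(v_j)}\,
\exp\Bigl(s\bigl(\zeta(T_j)-\g\zeta(P)+\tfrac13\delta\Delta'-\g u\bigr)\Bigr).
\end{equation}
The expansion of $\Omega_j$ in $s$ and $\gamma$ begins with $1/s$, and its coefficients are rational in $u$. Define a linear functional on $\Lambda=\Q[[q]][\ha,\hb]\otimes\bigwedge(\psi)$ by
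\begin{equation}\label{bracket}
\bigl\langle e^{s\ha}f(\hb,\psi)\bigr\rangle=\sum_{u_0\neq\infty}\ \Res_{u=u_0}\ du\int d\psi\ f(u,\psi)\,\Omega_1(s).
\end{equation}

\begin{theorem}\label{main}
There are classes $\ha=\alpha+h_1t$ and $\hb=\beta+h_2t\alpha+h_3t^2$, with $h_j\in\Q[[q]]$, which together with the $\psi_i$ generate the quantum ring. In these generators
$$QH=\Lambda\big/\{f:\ \langle ff_1\rangle=0\ \text{ for all } f_1\in\Lambda\}.$$
\end{theorem}

\begin{theorem}\label{modular}
Let $q=e^{2\pi i\tau}$. If $f$ is a product of $d$ of the generators $\ha,\hb,\psi_i$, then $\langle f\rangle$ is a holomorphic modular form of weight $2d-4\g$ for $\Gamma_0(2)$. Hence the relations are spanned over $\Q((q))$ by polynomials with modular coefficients, homogeneous when each generator is given weight $2$.
\end{theorem}

Let $\K$ be the algebraic closure of $\Q((q))$, and $\Sigma^{(j)}$ the $j$-th symmetric product.

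\begin{theorem}\label{spectrum}
The algebra $QH\otimes\K$ is the product of the following local algebras.
\begin{enumerate}
\item One for each $i\in\{1,2,3\}$ and each integer $k$ with $|k|\le\g$, where $k-\g$ is even if $i=1$ and odd otherwise. It is supported at
$$\hb=e_i,\qquad \ha=-\g e_i+k\sqrt{\Delta'(e_i)},$$
and has the dimension of $H^*(\Sigma^{(\g-|k|)})$. It is the algebra $R(B_{\g+k})$ presented in Section~\ref{local}.
\item One for each $u$ such that $C_u$ is smooth and $\g P=T_1$ on $C_u$. There are $\lfloor\g^2/4\rfloor$ such values. The algebra is $\bigwedge(\psi)\cong H^*(\J)$, supported at
$$\hb=u,\qquad \ha=\zeta(\g P)-\g\zeta(P)-\g u .$$
\end{enumerate}
\end{theorem}

For $g=2$ the factors have dimensions $1,1,6,6$. For $g=3$ the single factor of the second kind lies over $u=-2e_1$. As $q\to0$, the factors over $e_1$ and $e_2$ merge into $H^*(\N)$, and the others merge into the invariant cohomology of the fixed components with non-zero Higgs field. The group $\Gamma_0(2)$ interchanges $e_2$ and $e_3$. Thus S-duality exchanges a part of the cohomology of $\N$ with a part of the cohomology of the remaining fixed components.

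We do not compute the three series $h_j$. In the fixed determinant case we do not treat the classes on which $\Gamma$ acts non-trivially. The $L^2$ question of \cite{hausel} is not addressed here.

The closest earlier result is Mu\~noz's presentation of the quantum cohomology of $\N$ \cite{munoz}. His eigenvalues reappear as the leading terms $4k\sqrt{\pm q}$ of $\ha-\g/3$ and $\mp8q$ of $\hb+1/3$ over $e_1$ and $e_2$. For $\M$, Nesterov \cite{nes2,nes3} related quasimaps to Vafa--Witten theory and studied S-duality for genus one invariants. He suggested approaching genus zero through descendant insertions, as we do. Jiang and Tseng \cite{jt} study quantum multiplication by divisors for Hitchin systems. To our knowledge the ring has not been determined before.

Our calculation follows the treatment of Donaldson invariants by G\"ottsche and Zagier \cite{gz}, where Kronecker's series appears, and by G\"ottsche, Nakajima and Yoshioka \cite{gny}. In physics it corresponds to the $u$-plane integral \cite{mw}, applied to ruled surfaces in \cite{lm} and to the $N=2^*$ theory in \cite{mm}. Wall-crossing reaches only the curves of odd degree in $\N$, and leaves one function undetermined. We overcome both difficulties by using the fact that quantum cohomology has finite rank.

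The paper is organized as follows. Section~\ref{spaces} recalls the classical cohomology. In Section~\ref{curve} we expand $\Omega_j$, and in Section~\ref{local} we analyse its poles. Section~\ref{quasi} expresses $QH$ through integrals over spaces of Higgs sheaves on $\Sigma\times\PP^1$, which are localized in Section~\ref{fixed}. Section~\ref{rigid} determines the contribution of $\N$, and Section~\ref{proofs} proves the three theorems.

\section{Moduli spaces and their cohomology}\label{spaces}

Let $\omega\in H^2(\Sigma)$ be the class of a point, and $\rho_1,\dots,\rho_{2g}$ a symplectic basis of $H^1(\Sigma)$ with $\rho_i\rho_{i+g}=\omega$.

\subsection{The Jacobian and the symmetric products}

Let $\xi\in H^1(\J)\otimes H^1(\Sigma)$ be twice the mixed part of the first Chern class of a Poincar\'e bundle. Then $\xi^2=-2\vartheta\omega$, where $\vartheta$ is four times the theta class, so that $\int_\J\vartheta^g/g!=4^g$.

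By \cite{macdonald}, $H^*(\Sigma^{(j)})$ is generated by $H^1(\J)$ and a class $\eta$ of degree $2$. Poincar\'e's formula reads
\begin{equation}\label{poincare}
\int_{\Sigma^{(j)}}f=\Res_{\eta=0}\,d\eta\int_\J f\,\eta^{\g-j}e^{\vartheta/4\eta}.
\end{equation}
Both sides are zero for $j<0$. We put $b_j=\dim H^*(\Sigma^{(j)})$.

\subsection{The moduli space of Higgs bundles $\M$}

The universal classes are defined equivariantly by
$$c_2(\End\mathbb E)=2\alpha\otimes\omega+4\sum\psi_i\otimes\rho_i-\beta\otimes1 ,$$
so that $(\sum\psi_i\otimes\rho_i)^2=\gamma\otimes\omega$. The ring $H_\T^*(\M)^\Gamma$ is free over $\Q[t]$ and is generated by these classes \cite{ht1}.

The fixed locus of $\T$ consists of $\N$ and components $F_n$ for $n=1,3,\dots,2\g-1$ \cite{hitchin}. On $F_n$ the bundle is $L_1\oplus L_2$, with $\deg L_1-\deg L_2=n$ and Higgs field $L_1\to L_2K$. Modulo nilpotents, $\alpha$ restricts to $0$ on $\N$ and to $-nt$ on $F_n$.

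\subsection{The moduli space of stable bundles $\N$}

The group $\Gamma$ acts trivially on $H^*(\N)$. The Poincar\'e polynomial of $\N$ \cite{ab} gives
\begin{equation}\label{betti}
\dim H^*(\N)=g\,4^{\g}=\sum_{j<g}\binom{2g}{j}(g-j)^2=\sum_{|k|\le\g}b_{\g-|k|}.
\end{equation}
Thaddeus's formula for the intersection numbers \cite{thaddeus}, written as a generating function, is
\begin{equation}\label{thad}
\int_\N e^{s\alpha}f(\beta,\psi)=-2^{g-2}\Res_{a=0}\,da\int d\psi\ f(a^2,\psi)\,\frac{a^2e^{-2s\gamma/a^2}}{\sinh sa}.
\end{equation}

\subsection{Functionals and residues}\label{functionals}

For a linear functional $\ell$ on $\Lambda$ let $\Rad\ell=\{f:\ell(f\Lambda)=0\}$. The \emph{algebra of $\ell$} is $\Lambda/\Rad\ell$, with scalars extended to $\K$, and its dimension is the \emph{rank} of $\ell$. If some functionals have pairwise comaximal radicals, the radical of their sum is the intersection of the radicals.

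Normalize the valuation of $\K$ by $\val q=1$. We use the discs
$$\D_-=\{\val(u+\tfrac13)>0\}\ni e_1,e_2,\qquad \D_+=\{\val(u-\tfrac23)>0\}\ni e_3 .$$
Let $w$ be $u+\frac13$ or $u-\frac23$ respectively. An element of $\Q((w))((q))$ is \emph{meromorphic} on the disc if it is a quotient of an element of $\Q[[w,q]]$ by an element of $\Q[[q]][w]$. By Weierstrass division, its residue at $w=0$, taken coefficientwise in $q$, is the sum of its residues at the points of the disc.

Finally we fix an embedding of fields $\K\subset\C$. It lets us study the Laurent expansions of rational functions over $\K$ by complex analysis.

\section{The Seiberg--Witten curve}\label{curve}

The equation of $C_u$ is $y^2=x^3+\Delta'x^2+3u\Delta x+\Delta^2$. Hence $\wp=x+\Delta'/3$, and the discriminant is a non-zero constant times $\Delta^2$.

The quasi-periodicity of $\sigma$ and $\zeta$ shows that (\ref{Omega}) does not depend on the lifts of $P$ and $T_j$. The Laurent coefficients in $s$ of Hermite's function
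$$\frac{\sigma(s+v)}{\sigma(s)\sigma(v)}\,e^{-s\zeta(v)}$$
are polynomials in $\wp(v)$, $\partial_v\wp(v)$ and the coefficients of the curve. By the addition theorem $\zeta(v_j)+\zeta(T_j)-\g\zeta(P)$ is rational in $u$. So the coefficients of $\Omega_j$ are rational in $u$, provided that $\g P\ne T_j$ for general $u$. This last fact is shown in the proof of Proposition~\ref{poles}.

Choose a primitive period $\varpi$ of $dv$, holomorphic in $u$, and put $\nu=2\pi i/\varpi$. Then $e^{\nu v}$ identifies $C_u$ with $\C^*/Q^\Z$, where $|Q|<1$. Let $\bar x$ be the mean value of $x$ along $\varpi$, and put
$$\Theta(w)=2\sinh\frac w2\ \prod_{j>0}\frac{(1-Q^je^w)(1-Q^je^{-w})}{(1-Q^j)^2},\qquad \chi(v)=\partial_v\log\Theta(\nu v).$$
We have the classical formulas
\begin{equation}\label{classical}
\begin{gathered}
\sigma(v)=\nu^{-1}\Theta(\nu v)\,e^{-(\bar x+\Delta'/3)v^2/2},\\
x=\bar x-\partial_v\chi,\qquad \chi(v+\nu^{-1}\log Q)=\chi(v)-\nu .
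\end{gathered}
\end{equation}
The Seiberg--Witten differential is $\lambda=-2\Delta\,dv/x$. It has residues $\pm1$.

\begin{lemma}\label{periods}
We have $\nu'/\nu=-\bar x/2\Delta$ and $Q'/Q=\nu^2/2\Delta$. Modulo $2\pi i\Z$ the periods of $\lambda$ are
$$-4\pi i\,\chi(P)/\nu\qquad\text{and}\qquad -2\nu P-2\chi(P)\nu^{-1}\log Q .$$
Their $u$-derivatives are the periods $\varpi$ and $\nu^{-1}\log Q$ of $dv$.
\end{lemma}

\begin{proof}
In the coordinate $\mathsf x=u+\Delta/x$ the curve is $\mathsf y^2=(\mathsf x-u)\prod(\mathsf x-e_i)$, with $dv=d\mathsf x/2\mathsf y$ and $\lambda=-(\mathsf x-u)\,d\mathsf x/\mathsf y$. At fixed $\mathsf x$ we get $\lambda'=dv$ and $(dv)'=x\,dv/2\Delta$. Integrating the second identity over the two cycles with (\ref{classical}) gives $\nu'$ and $Q'$. The periods of $\lambda$ follow from the addition theorem in the form $\lambda=(\chi(v+P)-\chi(v-P)-2\chi(P))\,dv$.
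\end{proof}

Fix $j$ and a lift of $P$. The lifts $T$ of $T_j$, taken modulo $\varpi$, satisfy $e^{\nu T}=\pm Q^{n/2}$. Here $n$ runs over the even integers if $T_j=\varpi/2$ on $C_u$, and over the odd integers otherwise. For the lift with index $n$ put
\begin{equation}\label{Bn}
B_n=e^{\nu(T-\g P-\delta)},\qquad \alpha_n=-\g u-\g\chi(P)-\tfrac12n\nu-\delta\bar x .
\end{equation}
The formula for $\alpha_n$ makes sense for all $n\in\Z$ and does not involve $j$.

\begin{proposition}\label{kronecker}
For $0<\mathrm{Re}\,\nu s<-\log|Q|$,
$$\Omega_j(s)=\nu\sum_n\frac{e^{s\alpha_n}}{1-B_n}.$$
\end{proposition}

\begin{proof}
For the lift with index $n$ we have $\chi(T)=-n\nu/2$. So (\ref{classical}) gives
\begin{equation}\label{thetaform}
\Omega_j(s)=\nu\,e^{s\alpha_n}\,\frac{\Theta(\nu s+\nu v_j)}{\Theta(\nu s)\,\Theta(\nu v_j)},\qquad e^{-\nu v_j}=B_n .
\end{equation}
By Kronecker's identity the quotient is $\sum_{l\in\Z}e^{-l\nu s}/(1-Q^lB_n)$. Now use $Q^lB_n=B_{n+2l}$ and $\alpha_n-l\nu=\alpha_{n+2l}$.
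\end{proof}

\section{The local algebras}\label{local}

Let $\cS=\C[[\eta]]\otimes\bigwedge(\psi)$, filtered by giving $\eta$ order $1$ and $\psi_i$ order $\frac12$. Consider
\begin{equation}\label{shape}
B=\varrho(\eta)\,\eta^k\exp\bigl(\varrho_1(\eta)\gamma/\eta\bigr)\in\cS[\eta^{-1}],
\end{equation}
where $\varrho$ and $\varrho_1$ are units of $\C[[\eta]]$, and $\varrho(0)\neq1$ if $k=0$. Define
$$R(B)=\cS\big/\{f-fB:\ f\in\cS,\ fB\in\cS\}.$$

\begin{lemma}\label{RB}
The quotient of $\cS$ by the radical of
$$\ell_B(f)=\Res_{\eta=0}\,d\eta\int d\psi\,\frac{f}{1-B}$$
is $R(B)$, and has dimension $b_{\g-|k|}$. The functional $\ell_B$ vanishes in orders greater than $\g-|k|$. Up to a non-zero rational factor, $\ell_B(\gamma^{\g-|k|})$ is the value at $\eta=0$ of
$$\varrho^{\pm1}\varrho_1^{|k|+1}\quad\text{if }0<\pm k\le\g,\qquad\qquad \varrho\varrho_1/(1-\varrho)^2\quad\text{if }k=0 .$$
\end{lemma}

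\begin{proof}
An element $f$ is in the radical exactly when $f/(1-B)$ has no polar part. This is the first claim. Replacing $B$ by $B^{-1}$ changes the sign of $\ell_B$, so assume $k\ge0$. The last two claims follow by expanding $1/(1-B)$.

For the dimension, rescale the $\psi_i$ by a unit of $\C[[\eta]]$ to make $\varrho_1$ constant. By (\ref{poincare}), $I=\{f\in\cS:fB\in\cS\}$ is then the ideal of relations of $H^*(\Sigma^{(\g-k)})$. The radical is $(1-B)I$. The leading form of $1-B$ has order $0$ and is not a zero divisor in $\cS[\eta^{-1}]$. So the leading forms of $(1-B)I$ and of $I$ have the same Hilbert function, and the two ideals have the same codimension.
\end{proof}

For a formal Laurent series $V$ in $u-u_0$, define a functional by
$$\mu^{V,j}_{u_0}\bigl(e^{s\ha}f(\hb,\psi)\bigr)=\Res_{u=u_0}\,du\int d\psi\ V f(u,\psi)\,\bigl(\Omega_j(s)-1/s\bigr).$$

\begin{proposition}\label{poles}
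Suppose that $V$ has neither a zero nor a pole at $u_0$.
\begin{enumerate}
\item If $C_{u_0}$ is smooth, then $\mu^{V,j}_{u_0}\neq0$ exactly when $\g P=T_j$ on $C_{u_0}$. If $u_0$ is a simple solution of this equation, the algebra is $\bigwedge(\psi)$, supported at $\ha=\zeta(\g P)-\g\zeta(P)-\g u_0$.
\item The functional $\mu^{V,j}_{e_i}$ is a sum of functionals $\mu_{i,k}$ with $|k|\le\g$, where $k-\g$ is even if $i=j$ and odd otherwise. The algebra of $\mu_{i,k}$ is $R(B_{\g+k})$, with $\eta=u-e_i$. It is supported at the point $x_{i,k}$ where $\hb=e_i$ and $\ha=-\g e_i+k\sqrt{\Delta'(e_i)}$.
\item Let $i\in\{1,2\}$, $\val V(e_i)=0$ and $0\le l\le\g$. For $f\in\Lambda$,
$$\mu_{i,k}(\gamma^{\g-l}f)=\begin{cases}0&\text{if }|k|>l,\\ w_{i,k}\,f(x_{i,k})&\text{if }|k|=l,\end{cases}\qquad\text{where }\ \val w_{i,k}\le-\tfrac32|k| .$$
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with the nodal curve $C_{e_i}$, which is $y^2=x^2(x+\Delta'(e_i))$. Take for $\varpi$ the period of the vanishing cycle. Then $\nu$ is holomorphic at $e_i$, with $\nu^2=4\Delta'$ there, and $Q$ has a double zero. On the nodal curve $x=\nu^2W/(1-W)^2$, where $W=e^{\nu v}$. The section $T_i$ avoids the node, so it is $\varpi/2$. The section $P$ passes through the node, so it has a lift for which $e^{\nu P}$ has a simple zero.

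Let $d$ be the difference of the two roots of $\Delta$ other than $e_i$, and let $r$ be the value of $Q^{1/2}e^{-\nu P}$ at $e_i$. The duplication formula gives $x(2P)=9u^2/4-\Delta'$, whose value at $e_i$ is $d^2/4$. The $x$-coordinates of the two points $W=\pm Q^{1/2}$ differ by $\pm d\eta$, and also by $4\nu^2Q^{1/2}+O(Q)$. Hence at $e_i$
\begin{equation}\label{nodal}
(r-r^{-1})^2=16\Delta'/d^2,\qquad Q^{1/2}/\eta=\pm d/4\nu^2 .
\end{equation}
With $k=n-\g$ we have
$$B_n=\pm(Q^{1/2}e^{-\nu P})^{\g}\,Q^{k/2}\exp(2\nu\gamma/\Delta).$$
This has the form (\ref{shape}), with $\varrho_1(0)=8/\nu$. For $k=0$ we have $\varrho(0)=\pm r^\g\ne1$, because $r$ depends on $q$ by (\ref{nodal}). In particular no $B_n$ is identically $1$ at $\gamma=0$, so $\g P\neq T_j$ for general $u$.

The function $\chi(P)$ is holomorphic at $e_i$, with value $-\nu/2$. By Lemma~\ref{periods}, $\delta\bar x=4\gamma\nu'/\nu$ is holomorphic too. Thus $\alpha_n\in\cS$, with constant term $-\g e_i-k\nu/2$. The series of Proposition~\ref{kronecker} converges uniformly near $e_i$, and its terms with $|k|>\g$ are holomorphic. Taking residues term by term and applying Lemma~\ref{RB} proves part 2, for the square root $\sqrt{\Delta'}=-\nu/2$.

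For $i=1,2$ we have $\val\nu=\frac12$ and $\val d=0$. By (\ref{nodal}), $\val r=0$ and $\val\varrho(0)=-k$, while $\val\varrho_1(0)=-\frac12$. Lemma~\ref{RB} and the factor $\nu$ in Proposition~\ref{kronecker} now give part 3.

At a smooth fibre $\Omega_j$ is holomorphic unless $\g P=T_j$. In that case choose lifts which agree at $u_0$. The quotient of $\sigma$-functions in (\ref{Omega}) is then $1/v_j$ plus a function holomorphic in $u$, so the functional is non-zero. Its algebra is defined by two equations: $v_j=0$, and $\ha$ equals the coefficient of $s$ in the exponent of (\ref{Omega}). At a simple zero these determine $u$ and $\ha$ as functions of $\gamma$. This proves part 1.
\end{proof}

Formula (\ref{thetaform}) shows that near any $u_0$ the function $\Omega_j$ is jointly meromorphic in $(s,u)$. Its order of pole along $u=u_0$ is bounded independently of $s$. So $\mu^{V,j}_{u_0}$ is killed by a power of $\hb-u_0$, for every $V$.

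\begin{lemma}\label{nopole}
Let $u_0\neq e_3$. If $\mu=\mu^{V,1}_{u_0}-\mu^{V,2}_{u_0}$ has finite rank, then $V$ has no pole at $u_0$.
\end{lemma}

\begin{proof}
Choose $\varpi$ so that $\varpi/2$ is $T_1$ or $T_2$. At $e_1$ and $e_2$ the vanishing cycle has this property. The indices $n$ for $\Omega_1$ and $\Omega_2$ then have opposite parities.

Each $\Omega_j$ has residue $1$ at $s=0$ and satisfies $\Omega_j(s+\varpi)=(-1)^ne^{\varpi\alpha_0}\Omega_j(s)$. Hence the residue of $\Omega_1-\Omega_2$ at $s=\varpi$ is $\pm2e^{\varpi\alpha_0}$, which is holomorphic and invertible at $u_0$.

Finite rank implies that $\mu(e^{s\ha}f)$ is an exponential polynomial in $s$. Its integral over a small circle around $\varpi(u_0)$ is therefore zero. This says that
$$\Res_{u=u_0}\,du\int d\psi\ Vf\,e^{\varpi\alpha_0}=0$$
for all $f(u,\psi)$. So $V$ has no pole.
\end{proof}

\section{Quasimaps}\label{quasi}

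A quasimap from a curve $Y$ to $\M$ is a flat family $(E,\Phi)$ of Higgs sheaves on $\Sigma$, parametrized by $Y$, which lies in $\M$ outside a finite set. It is taken up to twisting by line bundles on $Y$, and its degree is $\int_Y\alpha$.

We quote the theory of these objects from Nesterov \cite{nes2}, who adapts \cite{ckm,zhou,nes1} to Higgs bundles. The formalism of relative points is that of \cite[\S6]{okounkov}. We need the following three properties.

\begin{enumerate}
\item[(Q1)] Let $Y$ be a nodal curve of genus $0$ with finitely many, possibly no, relative points. Quasimaps of fixed degree from $Y$, with chains of bubbles allowed at the nodes and relative points, form a Deligne--Mumford stack which is proper over the Hitchin base. It has an equivariant virtual class, and evaluation maps to $\M$ at the relative points. The invariants are unchanged when $Y$ is deformed, and split at a node by insertion of the diagonal of $\M$.
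\item[(Q2)] In positive degree the symplectic form gives a surjective cosection of the obstruction theory. So these virtual classes, and those defining the $I$-function, are divisible by $t$.
\item[(Q3)] The invariants of $\PP^1$ with three relative points are the three-point Gromov--Witten invariants, corrected by terms with further marked points. These points carry the classes $[zI_k(z)]_{z^{\ge0}}$ for $k>0$, where $I_k$ is the degree $k$ part of the $I$-function and $-z$ is the cotangent line class.
\end{enumerate}

Since $c_1(\M)=0$, the classes in (Q3) have cohomological degree $2$. By (Q2) they are multiples of $t\cdot1$. So the corrections vanish by the string equation, and the three-point invariants define the usual quantum product $\star$.

By a \emph{tautological class} we mean a polynomial $f$ in the K\"unneth components of $\ch(E^\vee\otimes E)$ on $\Sigma\times\{y\}$, for an ordinary point $y\in Y$. Let $QM_k$ be the space of degree $k$ quasimaps from $\PP^1$ with no relative points. On the surface $X=\Sigma\times\PP^1$ its virtual tangent space is
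\begin{equation}\label{tangent}
-\RHom(E,E)_0+\RHom(E,E\otimes K\ft)_0 .
\end{equation}
Here $K$ is the canonical bundle of $\Sigma$, $\ft$ is the character of weight $t$, and the subscript denotes the trace-free part. Using localization, put
$$\ell(f)=\sum_kq^k\int_{[QM_k]^{vir}}f .$$

The next construction is that of quantum tautological classes in \cite{psz}.

\begin{proposition}\label{kirwan}
There is a degree preserving homomorphism $\kappa$ from tautological classes to the quantum ring such that $\ell(f)=\int_\M\kappa(f)$. Modulo $qt$ it is restriction to $\M$.
\end{proposition}

\begin{proof}
Take $\PP^1$ with one relative point. Insert $f$, push forward by the evaluation map, and sum over degrees. The evaluation map is proper, so this defines a non-localized, $\Gamma$-invariant class $\kappa(f)$. The last claim is (Q2).

Insert $f$ and $f_1$ at two points, and degenerate the curve so that each point lies on its own tail. By (Q1), $\kappa(ff_1)=\kappa(f)\star\kappa(f_1)$. In particular $\kappa(1)$ is an idempotent congruent to $1$, so it is $1$. Breaking the unmarked $\PP^1$ into two components gives $\ell(f)=\int_\M\kappa(f)\kappa(1)$.
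\end{proof}

We regard $\Lambda$ as an algebra of tautological classes through
\begin{equation}\label{shift}
\hb-4\sum\psi_i\otimes\rho_i-2\ha\otimes\omega=-c_2(\End E)+h\cdot(t+\g\omega)^2 ,
\end{equation}
where $h\in-\frac13+q^2\Q[[q^2]]$ is the series of Theorem~\ref{NO} below. Then $\kappa(\ha)$ and $\kappa(\hb)$ have the form stated in Theorem~\ref{main}, and $\kappa(\psi_i)=\psi_i$ for reasons of degree.

Now set $t=1$. By Nakayama's lemma $\kappa:\Lambda\to QH$ is onto. The pairing on $QH$ is perfect, so
\begin{equation}\label{QHrad}
QH=\Lambda/\Rad\ell .
\end{equation}

A fixed quasimap sends the generic point of $\PP^1$ to $\N$ or to some $F_n$. Accordingly $\ell=\ell_\N+\sum\ell_n$. On the fixed loci of the first kind $\Phi=0$, and the virtual normal bundle is the second term of (\ref{tangent}). Let $\ell'$ be defined like $\ell_\N$, but with $K$ replaced in the normal bundle by $K(-1)=K\boxtimes{\cal O}_{\PP^1}(-1)$. Note that $\ell'\equiv\int_\N$ modulo $q$.

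\begin{corollary}\label{split}
The radicals of $\ell_\N$ and the $\ell_n$ are pairwise comaximal. The rank of $\ell_\N$ is $\dim H^*(\N)$, and $\Rad\ell'=\Rad\ell_\N$.
\end{corollary}

\begin{proof}
Modulo $q$, the ring $QH$ is the product of the invariant cohomology rings of the fixed components. The idempotents lift to $QH$. They are $q$-adic limits of polynomials in $\kappa(\alpha)$ which equal $1$ to high order at one of $0,-1,-3,\dots,1-2\g$ and vanish to high order at the others. The same polynomials separate the fixed loci in $QM_k$. So $\ell_\N$ and the $\ell_n$ are the traces of the corresponding factors of $QH$. This gives the first two claims.

We have $\ell'(f)=\ell_\N(f\epsilon)$, where $\epsilon$ is the Euler class of $\RHom(E,E\otimes K\ft)_0$ on $\Sigma\times\{y\}$. By Riemann--Roch, $\epsilon=1+\epsilon_1+\epsilon_2+\cdots$, with $\epsilon_j$ tautological of degree $2j$. For reasons of dimension $\ell_\N(f\epsilon_j)\to0$ $q$-adically. Hence $\sum\kappa(\epsilon_j)$ converges in the factor belonging to $\N$. Its sum is invertible, because it is invertible modulo $q$.
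\end{proof}

\section{The fixed loci}\label{fixed}

\subsection{The prepotential}

Let $M(2,k)$ be the moduli space of framed torsion-free sheaves of rank $2$ with $c_2=k$ on $\C^2\subset\PP^2$. Give $\C^2$ the weights $\varepsilon_1,\varepsilon_2$, and the framing the weights $\pm a/2$. Write $[w]$ for the character of weight $w$. Nekrasov's free energy with adjoint matter is
$${\cal F}=\varepsilon_1\varepsilon_2\log\sum_kq^{2k}\int_{M(2,k)}e\Bigl(TM(2,k)\otimes\bigl[t-\tfrac{\varepsilon_1+\varepsilon_2}2\bigr]\Bigr).$$

\begin{theorem}[Nekrasov--Okounkov]\label{NO}
The series ${\cal F}$ is regular at $\varepsilon=0$, with value $F\in t^2q^2\,\Q[t^2/a^2][[q^2]]$. Put
$$p=q\Bigl(1-\frac{t^2}{a^2}\Bigr)e^{-F_{aa}},\qquad z=\frac{a-t}{a+t}\,e^{F_{at}},\qquad u=a^2-2qF_q+ht^2 .$$
For a suitable $h\in-\frac13+q^2\Q[[q^2]]$, and $t=1$, the periods of $\lambda$ on $C_u$ are $2\pi ia$ and $2a\log p-2\log z$, modulo $2\pi i\Z$.
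\end{theorem}

This is the rank $2$ case of \cite[\S6]{no}; see also \cite{gl}. The quartic in the proof of Lemma~\ref{periods} is the quotient of the elliptic Calogero--Moser spectral curve by an involution. By homogeneity the instanton part of the second period is $-2F_a$, and the formula for $u$ is the renormalization group equation of \cite{dp}. In our normalization
$$F=2t^2(1-t^2/a^2)\,q^2+\cdots,\qquad h=-\tfrac13+16q^2+\cdots .$$
All these identities are read as expansions in $q$, that is, on the Tate curve.

Compare the theorem with Lemma~\ref{periods}, noting that $a\,\partial_a\log p=\partial_a\log z$ at $t=1$. We obtain
\begin{equation}\label{tate}
\nu=u_a,\quad Q=p^2,\quad e^{\nu P}=z,\quad e^{\nu T_1}=p,\quad \chi(P)=-a\nu/2 .
\end{equation}
The signs and integers left open by the comparison are fixed at the leading order in $q$. Indeed at $q=0$ the point $W=(a-1)/(a+1)$ has coordinates $(0,\Delta)$, and $x(T_1)-x(T_2)=16q(a^2-1)+\cdots=4\nu^2p+\cdots$.

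Thus for $\Omega_1$ the index $n$ is odd and $B_n=p^nz^{-\g}e^{-\nu\delta}$. Expanding the geometric series in Proposition~\ref{kronecker} gives
\begin{equation}\label{qexp}
\frac{\Omega_1(s)}{\nu}=\frac{e^{s\alpha_0}}{2\sinh(\nu s/2)}+\sum_{n>0\ \rm odd}\ \sum_{m>0}\bigl(e^{s\alpha_n}B_n^m-e^{s\alpha_{-n}}B_{-n}^{-m}\bigr).
\end{equation}

\subsection{Integrals over Hilbert schemes}

Consider sheaves $E=E_1\oplus E_2$ on $X$ with fixed determinant, where $E_i=I_{Z_i}\otimes L_i$ and $Z_i\in X^{[k_i]}$. The line bundles are parametrized by $\J$. We give $\cL=L_1L_2^{-1}$ an auxiliary weight $a$, so that
$$c_1(\cL)=a+n\omega-m\omega'+\xi .$$
Here $n$ is odd and $\omega'$ is the class of a point of $\PP^1$. Since $c_2(\End E)=-c_1(\cL)^2+4[Z_1]+4[Z_2]$, the degree of $E$ is $nm+2k_1+2k_2$. For $K'=K$ or $K(-1)$, and $f\in\Lambda$, define the following class on $\J$:
$$\cZ^{K'}_{n,m}(f)=\sum_{k_1,k_2}q^{nm+2k_1+2k_2}\!\!\int_{X^{[k_1]}\times X^{[k_2]}}\!\!f\ \frac{e\bigl(\RHom(E_1,E_2)+\RHom(E_2,E_1)\bigr)}{e\bigl(\RHom(E,E\otimes K'\ft)_0\bigr)}.$$
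We identify $H^*(\J)$ with $\bigwedge(\psi)$ by $\sum\psi_i\otimes\rho_i=-\nu\xi/4$. Then
\begin{equation}\label{berezin}
\gamma=-\nu^2\vartheta/8,\qquad\delta=\nu^2\vartheta/4\Delta,\qquad\int_\J=(-\nu^2/2)^g\int d\psi .
\end{equation}

\begin{proposition}\label{hilb}
There are a series $V_0\in1+q^2\Q[a^{-2}][[q^2]]$ and units $U_n$ of $\Q[[a-1,q]]\otimes\bigwedge(\psi)$ such that, at $t=1$,
\begin{align*}
\cZ^{K(-1)}_{n,m}(f)&=(-1)^ga^{-2\g}\,V_0\,B_n^m\,f(\alpha_n,u,\psi),\\
\cZ^{K}_{n,m}(f)&=q^{-n}U_n\,B_n^{m+1}\,f(\alpha_n,u,\psi).
\end{align*}
\end{proposition}

\begin{proof}
It suffices to treat the generating function $f=\exp\frac14\int_XD\,c_2(\End E)$. Here $D$ is $\omega'$ times a general even element of $H^*(\Sigma)$ with formal coefficients.

\emph{The term $k_1=k_2=0$.} On $\Sigma$, Riemann--Roch gives
\begin{align*}
e(R\Gamma(\cL^{\pm1}))&=(\pm a)^{\pm n-\g}\,e^{\mp\vartheta/a},\\
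e(R\Gamma(\cL^{\pm1}K\ft))&=(1\pm a)^{\pm n+\g}\,e^{-\vartheta/(1\pm a)} .
\end{align*}
On $X$ the classes in the first line occur to the power $1\mp m$. Those in the second occur in the denominator, to the power $1\mp m$ for $K'=K$ and $\mp m$ for $K'=K(-1)$. So for $K(-1)$ and $f=1$ this term is
$$(-1)^ga^{-2\g}\bigl(p_0^n\,z_0^{-\g}\,e^{-\vartheta\,\partial_a\log p_0}\bigr)^m,\qquad p_0=q(1-a^{-2}),\quad z_0=\frac{a-1}{a+1}.$$
For $K$ there is one more factor, independent of $m$. It is $(a-1)^{n-\g}e^{-\vartheta/(a-1)}$ times a unit at $a=1$.

\emph{The full sum.} We claim that its ratio to the term $k_1=k_2=0$ is
\begin{equation}\label{universal}
\exp\int_X{\cal F}\bigl(c_1(\cL),\ t+c_1(K')+\tfrac12c_1(X),\ qe^{D/2}\bigr).
\end{equation}
The arguments replace $a,t,q$, and the $\varepsilon_i$ are replaced by the Chern roots of $X$.

This is the universality argument of \cite{egl}, used as in \cite[\S5]{gny}. The recursion of \cite{egl} applies to any smooth projective family of surfaces, and reduces the integrals to fibre powers of the surface. It expresses each coefficient of the ratio as a universal polynomial in the fibre integrals of monomials in $c_1(\cL)$, $c_1(K')$, $D$ and $c_i(X)$. The ratio is multiplicative under disjoint union, so its logarithm is linear in these fibre integrals. The coefficients can be found equivariantly on toric surfaces, where localization gives (\ref{universal}).

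The series ${\cal F}$ is even in $a$ by Weyl symmetry. It is even in $t$, because the tangent weights come in pairs $w$ and $\varepsilon_1+\varepsilon_2-w$. Being homogeneous of degree $2$, it is also even in $\varepsilon$. Its terms quadratic in $\varepsilon$ contribute to (\ref{universal}) a factor $V_0$ of the stated form, independent of $n,m,\xi,K'$ and $D$.

It remains to expand $F$. The second argument in (\ref{universal}) is $t+\g\omega$ for $K(-1)$, and $t+\g\omega+\omega'$ for $K$. As $\omega'^2=0$, we get three separate terms.

The first is $-m(nF_{aa}+\g F_{at}-\vartheta F_{aaa})$. It turns $p_0,z_0$ into $p,z$. By Lemma~\ref{periods} and (\ref{berezin}) we have $\vartheta\,\partial_a\log p=\nu\delta$, so we obtain $B_n^m$.

The second is $\int_\Sigma F_t$, and occurs only for $K$. We absorb its exponential into $U_n$.

The third is linear in $D$. Together with the value of $f$ at $k_1=k_2=0$, it has the effect of replacing the class (\ref{shift}) by
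$$u(a+n\omega+\xi,\ t+\g\omega)=u+\nu\xi+(n\nu+\g u_t-\vartheta u_{aa})\,\omega .$$
Now $u_t=2u-a\nu=2u+2\chi(P)$ by homogeneity and (\ref{tate}). Also $\vartheta u_{aa}=\vartheta\nu\nu'=-2\delta\bar x$ by Lemma~\ref{periods}. So $\hb$ becomes $u$ and $\ha$ becomes $\alpha_n$.
\end{proof}

\subsection{The two kinds of fixed loci}

\begin{proposition}\label{loci}
With residues taken coefficientwise in $q$,
$$\ell_n(f)=-\sum_{m\ge0}\Res_{a=1}\,da\int_\J\cZ^K_{n,m}(f).$$
For a monomial $f$, the part of $\ell'(f)$ which is odd in $q$ is
$$-\sum_{n,m>0\ \rm odd}\Res_{a=0}\,da\int_\J\cZ^{K(-1)}_{n,m}(f).$$
\end{proposition}

\begin{proof}
A fixed quasimap to $F_n$ is a sheaf $E_1\oplus E_2$ as above, with $m\geq0$, together with a non-zero map $E_1\to E_2\otimes K$ up to scale. These form \'etale covers of nested Hilbert schemes of curves and points on $X$, with hyperplane class $\eta=t-a$. The fixed part of (\ref{tangent}) agrees in $K$-theory with the virtual tangent space used by Gholampour and Thomas \cite{gt}. So the virtual classes agree by \cite{siebert}.

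Here $p_g(X)=0$, and $H^2(\cL^{-1}K)=0$ for all $\cL$ because $m\ge0$. Under these hypotheses \cite[Theorem 7]{gt} says that the push-forward of $\eta^j$ to $\J\times X^{[k_1]}\times X^{[k_2]}$ is the Segre class
$$\Res_{\eta=0}\ \frac{\eta^j\,d\eta}{e(\RHom(E_1,E_2\otimes K\ft))},$$
where $\RHom(E_1,E_2\otimes K\ft)$ has weight $\eta$. The other factors in $\cZ^K_{n,m}$ are the inverse Euler class of the moving part of (\ref{tangent}). This gives the first formula.

A fixed quasimap to $\N$ is a torsion-free sheaf on $X$ which is stable on the general copy of $\Sigma$. In a given degree $k$ this is stability for the polarization $\omega'+c\,\omega$ with $c>0$ small \cite[\S5.3]{hl}. If $k$ is odd, then $E$ has odd degree on $\PP^1$. For large $c$ a stable sheaf would be semistable on the general $\PP^1$, so the moduli space is empty.

We apply Mochizuki's rank $2$ wall-crossing formula for surfaces with $p_g=0$ \cite{mochizuki}. Let $H_+$ and $H_-$ be general polarizations, and $f_1$ a polynomial in the K\"unneth components of $\ch(E^\vee\otimes E)$. The virtual integral of $f_1$ for $H_+$ minus that for $H_-$ is
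$$-\sum\Res_{a=0}\,da\int f_1(E_1\oplus E_2)\ e\bigl(\RHom(E_1,E_2)+\RHom(E_2,E_1)\bigr).$$
The sum is over the spaces of pairs $(E_1,E_2)$ with $\cL\cdot H_+>0>\cL\cdot H_-$. The determinant is fixed by inserting the class of a fibre of the determinant map. The sign is that of $\PP(\mathrm{Ext}^1(E_1,E_2))$, whose hyperplane class is $-a$.

Our walls are at $c=n/m$, with $n$ and $m$ positive and odd. Taking for $f_1$ the product of $f$ with the inverse Euler class in the definition of $\ell'$ gives the second formula.
\end{proof}

\section{A rigidity theorem}\label{rigid}

Put $V=(\nu/2a)^{2\g}V_0$ and $w=u+\frac13$. Then $V\in1+q^2\Q[w^{\pm1}][[q^2]]$. For $j=1,2$ define, coefficientwise in $q$,
$$\tilde\ell_j\bigl(e^{s\ha}f(\hb,\psi)\bigr)=-2^{g-2}\Res_{w=0}\,du\int d\psi\ Vf(u,\psi)\bigl(\Omega_j(s)-1/s\bigr).$$
The substitution $q\mapsto-q$ interchanges $e_1$ and $e_2$, and hence $\tilde\ell_1$ and $\tilde\ell_2$. Let $\ell''$ be the image of $\ell'$ under it.

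\begin{lemma}\label{odd}
We have $\ell'-\ell''=\tilde\ell_1-\tilde\ell_2$, and $\ell'\equiv\tilde\ell_1$ modulo $q^2$.
\end{lemma}

\begin{proof}
The map $a\mapsto u$ is a double cover with $du=\nu\,da$. Its involution $a\mapsto-a$ sends $\nu,\alpha_n,B_n$ to $-\nu,\alpha_{-n},B_{-n}^{-1}$. So by (\ref{qexp}), and up to a term in $1/s$, the value $\tilde\ell_1(e^{s\ha}f)$ equals
$$-2^{g-2}\Res_{a=0}\,da\int d\psi\ \nu^2Vf\cdot\Bigl(\frac{e^{s\alpha_0}}{4\sinh(\nu s/2)}+\sum_{n>0\ \rm odd}\ \sum_{m>0}e^{s\alpha_n}B_n^m\Bigr).$$
The part odd in $q$ comes from odd $m$. It is the odd part of $\ell'$, by (\ref{berezin}) and Propositions~\ref{hilb} and~\ref{loci}.

At $q=0$ we have $\nu=2a$, $u=a^2-\frac13$ and $\alpha_0=\g/3-2\gamma/a^2$, while $\ha=\alpha+\g/3$ and $\hb=\beta-\frac13$. So the constant term is (\ref{thad}), which is also the constant term of $\ell'$.
\end{proof}

\begin{theorem}\label{rigidity}
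The series $V$ is a unit of $\Q[[w,q]]$, and $\ell'=\tilde\ell_1$. The equation $\g P=T_1$ holds on no smooth curve $C_u$ with $u\in\D_-$.
\end{theorem}

\begin{proof}
Let $\mu=\ell'-\ell''=\tilde\ell_1-\tilde\ell_2$ and $b=\dim H^*(\N)$. By Corollary~\ref{split}, $\ell'$ and $\ell''$ have rank $b$. So $\mu$ has rank at most $2b$.

\emph{Step 1: $V$ is a unit.} Some non-zero polynomial $\pi(\hb)$ lies in $\Rad\mu$. Let $\varphi(u)$ be a non-zero coefficient of $\Omega_1-\Omega_2$. After multiplying $\pi$ by the denominator of $\varphi$, we may assume that $\pi\varphi\in\Q[[q]][w]$. Then $\Res w^i\pi\varphi V\,dw=0$ for all $i\geq0$, so $\pi\varphi V\in\Q[[w,q]]$.

By Weierstrass preparation, $V$ is a unit times a quotient of two coprime distinguished polynomials. They have the same degree, because $V\equiv1$ modulo $q$. So $V$ is meromorphic on $\D_-$, with as many zeros as poles.

By Section~\ref{functionals}, $\mu$ is a constant times the finite sum of the functionals $\mu^{V,1}_{u_0}-\mu^{V,2}_{u_0}$ over $u_0\in\D_-$. Each summand is killed by a power of $\hb-u_0$. So each can be cut out of $\mu$ by a polynomial in $\hb$, and has finite rank. By Lemma~\ref{nopole}, $V$ has no poles in $\D_-$. Hence it has no zeros either, and is a unit.

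\emph{Step 2: the algebra of $\mu$.} Proposition~\ref{poles} now applies. At each of $e_1$ and $e_2$, the functions $\Omega_1$ and $\Omega_2$ together contribute every $k$ with $|k|\le\g$ exactly once. The points $x_{i,k}$ are distinct. By (\ref{betti}) these contributions already have total rank $2b$. So $\mu$ has rank $2b$ and no smooth fibre contributes. This proves the last assertion of the theorem.

The module $\Lambda\mu$ is contained in $\Lambda\ell'+\Lambda\ell''$. By dimension, $\Lambda\mu=\Lambda\ell'\oplus\Lambda\ell''$ over $\K$. The projection to the first summand is an idempotent endomorphism of a cyclic module. So it is multiplication by an idempotent of the algebra of $\mu$, and $\ell'$ is the sum of some of the local summands of $\mu$. The same is true of $\tilde\ell_1$. Therefore
$$\ell'-\tilde\ell_1=2^{g-2}\sum_{i=1,2}\ \sum_{|k|\le\g}c_{i,k}\,\mu_{i,k},\qquad c_{i,k}\in\{0,\pm1\}.$$

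\emph{Step 3: all $c_{i,k}$ vanish.} Suppose not, and choose $c_{i,k}\ne0$ with $l=|k|$ minimal.

If $l>0$ there are four points $x_{i',\pm l}$. The values of $\ha$ at them are $\g/3\pm4l\sqrt{\pm q}+\cdots$, and their differences have valuation $\frac12$. Let $f$ be the monic cubic in $\ha$ vanishing at the three points other than $x_{i,k}$. If $l=0$, let $f=\hb-e_{3-i}$.

In both cases $f$ has coefficients of non-negative valuation, and $\val f(x_{i,k})\le\frac32$. By Proposition~\ref{poles}(3),
$$(\ell'-\tilde\ell_1)(\gamma^{\g-l}f)=\pm2^{g-2}\,w_{i,k}\,f(x_{i,k}).$$
The right side has valuation at most $\frac32$. The left side has valuation at least $2$ by Lemma~\ref{odd}. This is a contradiction.
\end{proof}

\section{Proof of Theorems~\ref{main}, \ref{modular} and \ref{spectrum}}\label{proofs}

We first locate the remaining poles of $\Omega_1$.

\begin{lemma}\label{torsion}
The equation $\g P=T_1$ has exactly $\lfloor\g^2/4\rfloor$ solutions $u\in\K$ with $C_u$ smooth. They are simple and lie in $\D_+$.
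\end{lemma}

\begin{proof}
There are none in $\D_-$, by Theorem~\ref{rigidity}. Every other point is $u(a)$ with $\val a\le0$. There the series of Theorem~\ref{NO} converge, and by (\ref{tate}) the equation says that $z^\g=p^n$ for some odd $n$. Outside $\D_+$ we have $\val z=0<\val p$, so there is no solution.

On $\D_+$ we can use $a-1$ as a coordinate. The equation becomes $(a-1)^{\g-n}=q^nU$, with $U$ a unit of $\Q[[a-1,q]]$. It has $\g-n$ simple roots in the disc if $0<n<\g$, and none otherwise. The sum of $\g-n$ over these odd $n$ is $\lfloor\g^2/4\rfloor$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The generators were constructed in Section~\ref{quasi}. By (\ref{QHrad}) we must show that $\ell$ and $\langle\,\cdot\,\rangle$ have the same radical. By Lemma~\ref{torsion} all poles in (\ref{bracket}) lie in $\D_-$ or $\D_+$.

The contribution of $\D_-$ differs from $\tilde\ell_1$ only by a constant and the unit $V$. By Theorem~\ref{rigidity} and Corollary~\ref{split}, its radical is $\Rad\ell_\N$.

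The contribution of $\D_+$ is the coefficientwise residue at $a=1$, which we read off from (\ref{qexp}). Up to a unit, $B_n$ is $q^n(a-1)^{n-\g}e^{-\vartheta/(a-1)}$, and $\vartheta^{g+1}=0$. So only the terms $B_n^m$ with $0<n<2\g$ have poles. The contribution is therefore the sum over these odd $n$ of the functionals
$$f\longmapsto\sum_{m\geq0}\Res_{a=1}\,da\int d\psi\ \nu^2B_n^{m+1}f(\alpha_n,u,\psi).$$
By Propositions~\ref{hilb} and~\ref{loci}, this functional differs from $\ell_n$ by the factor $q^n$ and a unit of $\Q[[a-1,q]]\otimes\bigwedge(\psi)$. Both functionals are continuous on this ring, and the image of $\Lambda$ is dense in it. So they have the same radical.

The radicals of $\ell_\N$ and the $\ell_n$ are pairwise comaximal. Hence the radical of $\langle\,\cdot\,\rangle$ is their intersection, which is $\Rad\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{modular}]
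Regard the $e_i$ as variables with sum zero. Give $u$, $e_i$ and $\psi_i$ weight $2$, and give $s$ and $v$ weight $-2$. Then $\Omega_1$ is homogeneous of weight $2$ and symmetric in $e_2,e_3$. Since $du$ has weight $2$ and $\int d\psi$ has weight $-4g$, the value $\langle f\rangle$ has weight $2d-4\g$.

At $u=1$ and $e_i=0$ the curve is the cuspidal cubic, on which $\wp(v)=v^{-2}$. There $\Delta=1$, $\wp(P)=1$, $\wp(\g P)=\g^{-2}$ and $\wp(T_1)=0$. The addition formulas for $\g P-T_1$ have only powers of $\wp(\g P)-\wp(T_1)$ in their denominators. So the coefficients of $\Omega_1$ are regular at this point.

By homogeneity each coefficient is a power of $u$ times a power series in the $e_i/u$. Since $\langle f\rangle$ is minus the residue at $u=\infty$, it is a polynomial in $e_1$ and $(e_2-e_3)^2=\theta_4^8$. These are modular forms for $\Gamma_0(2)$, of weights $2$ and $4$. The last statement follows because the radical of a functional commutes with extension of the ground field.
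\end{proof}

\begin{proof}[Proof of Theorem~\ref{spectrum}]
By Theorem~\ref{main}, $QH\otimes\K$ is the algebra of the functional $\sum_{u_0}\mu^{1,1}_{u_0}$. Proposition~\ref{poles} and Lemma~\ref{torsion} write this as a sum of functionals supported at distinct points, with exactly the algebras listed. Their dimensions are given by Lemma~\ref{RB}.
\end{proof}

\end{document}
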